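\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\KK}{\mathcal{K}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

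\begin{document}

\title{Zero-cycles on tori and the generic crossed product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be an algebraic torus over a field $k$ of characteristic zero, with a smooth projective model $X$. Merkurjev showed that the natural map $\psi:T(k)/R\to A_0(X)$ is an isomorphism when $\dim T\leq3$. We answer the question whether $\psi$ is a homomorphism for every torus. In general it is not, and we give counterexamples in dimension $5$ and over $\CC((t_1))((t_2))$. Over $p$-adic fields and number fields it always is. The proof uses the lattice of flows on a Cayley graph to turn crossed products over curves into rational equivalences.

Over these arithmetic fields we also prove that $\psi$ is an isomorphism for all tamely ramified tori. For an arbitrary torus over a number field, we show that the everywhere locally trivial classes in $A_0(X)$ form a finite group, which we determine.
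\end{abstract}

\maketitle

\section{Introduction}

The Chow group $CH_0(X)$ of a smooth projective variety $X$ over a field $k$ collects the points of $X$ over all the finite extensions of $k$. If $X$ is geometrically rational, then the subgroup $A_0(X)$ of classes of degree zero has finite exponent. Since infinitely many fields take part in its definition, it is difficult to compute this group, or even to decide whether it is finite.

The situation is better for rational points when $X$ is a compactification of a torus $T$. Here the group $T(k)/R$ of $R$-equivalence classes was computed by Colliot-Th\'el\`ene and Sansuc \cite{CTS77}. It equals $H^1(k,S)$, where $S$ is the torus whose character lattice is the geometric Picard group of $X$. Points are compared with cycles by the injective map
\[
\psi:T(k)/R\longrightarrow A_0(X),\qquad t\longmapsto[t]-[1].
\]
Merkurjev proved in \cite{Mer} that $\psi$ is an isomorphism if $\dim T\leq3$. This leaves the question whether $\psi$ is a homomorphism, or even an isomorphism, for every torus (see \cite{Mer} and also \cite{Kahn}).

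Over local and global fields the question is part of an older problem. For rational surfaces, the finiteness of $A_0(X)$ is due to Bloch \cite{Bloch} and Colliot-Th\'el\`ene \cite{CT83}. Colliot-Th\'el\`ene and Sansuc conjectured in \cite{CTS81} that the everywhere locally trivial classes on such a surface form the Tate--Shafarevich group $\Sha^1(k,S)$, and Salberger proved it for conic bundles \cite{Salb}. In higher dimension, Colliot-Th\'el\`ene \cite{CT05} showed that the prime to $p$ part of $A_0(X)$ is finite when $X$ compactifies a connected linear group over a $p$-adic field. Saito and Sato \cite{SS} obtained general finiteness theorems away from $p$. For tori over number fields, the image of $A_0(X)$ in the local groups is described by the work of Liang \cite{Liang}. To our knowledge, the kernel was not known to be finite.

In this paper we show that the answer to the question above is negative in general, while $\psi$ is always a homomorphism over $p$-adic fields and number fields. Throughout, $k$ has characteristic zero and $L/k$ is a finite Galois extension splitting $T$, with group $G$. We begin with the local result.

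\begin{thm}\label{thm:local}
Let $k$ be a finite extension of $\QQ_p$. Then:
\begin{enumerate}
\item The map $\psi$ is a split injective homomorphism, and its cokernel is killed by a power of $p$.
\item If the $p$-Sylow subgroups of $G$ are cyclic, then $\psi$ is an isomorphism.
\end{enumerate}
\end{thm}

The next theorem passes from the completions to a number field. It has no hypothesis on the torus.

\begin{thm}\label{thm:global}
Let $k$ be a number field. Then $\psi$ is a split injective homomorphism, and it identifies the finite group $\Sha^1(k,S)$ with the kernel of $A_0(X)\to\prod_vA_0(X_{k_v})$.
\end{thm}

\begin{cor}\label{cor:global}
Let $k$ be a number field. Assume that for every prime $p$ and every place $v\mid p$, the decomposition group $G_v$ has cyclic $p$-Sylow subgroups, as happens when $L/k$ is tamely ramified. Then $\psi$ is an isomorphism. In particular $A_0(X)$ is finite.
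\end{cor}

Over iterated Laurent series fields the behavior is the opposite one, and there are no relations modulo $p$ between the $R$-equivalence classes.

\begin{thm}\label{thm:laurent}
Let $p$ be a prime, $k=\CC((t_1))\cdots((t_r))$ and $L=k(t_1^{1/p},\dots,t_r^{1/p})$. Then the classes $[t]$, for $t\in T(k)/R$, are linearly independent in $CH_0(X)/p$. If $r=2$ they form a basis.
\end{thm}

\begin{cor}\label{cor:counter}
The map $\psi$ is neither a homomorphism nor surjective in the following cases:
\begin{enumerate}
\item $r=2$, $p$ is odd and $T$ is the norm one torus of $L/k$.
\item $r=3$, $p=2$ and $T$ is a suitable torus of dimension $5$.
\end{enumerate}
\end{cor}

Thus cohomological dimension $2$ is not enough for Theorem \ref{thm:local}. Two cases remain undecided here. One is dimension $4$ over a general field. The other is the $p$-primary cokernel of $\psi$ for wildly ramified tori with noncyclic $p$-Sylow subgroups, which we do not prove to be zero or finite.

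Our main tool for the positive results comes from David's study \cite{David} of the generic crossed product (see also \cite{Salt}), where a $2$-cocycle is read as a homomorphism on the lattice of flows of a Cayley graph. Over a local field, the torus of this lattice carries a point from which every $R$-equivalence class on every torus split by $L$ is obtained. Relations between zero-cycles can then be written down as cyclic algebras over a curve.

Section \ref{sec:prelim} recalls what we need about lattices and tori. Flows are introduced in Section \ref{sec:flows} and are applied to local fields in Section \ref{sec:local}. Number fields are treated in Section \ref{sec:global}, and the counterexamples are given in Section \ref{sec:laurent}.

\section{$G$-lattices, tori and zero-cycles}\label{sec:prelim}

Let $n=|G|$ and let $M$ be the character lattice of $T$. A $G$-lattice is \emph{flasque} (resp.\ \emph{coflasque}) if its $\hat H^{-1}$ (resp.\ $H^1$) vanishes on all the subgroups of $G$. Duality exchanges these notions. A torus is \emph{flasque} (resp.\ \emph{quasi-trivial}) if its character lattice is flasque (resp.\ a permutation lattice).

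As $CH_0$ is a birational invariant of smooth projective varieties, we may take for $X$ a toric model, defined by a $G$-stable fan \cite{CTHS}. The boundary divisors give a flasque resolution $0\to M\to\mathrm{Div}\to\Pic(X_L)\to0$. Its dual is an exact sequence
\[
1\longrightarrow S\longrightarrow P\longrightarrow T\longrightarrow1
\]
with $P$ quasi-trivial and $S$ flasque. The $S$-torsor $P\to T$ extends to the universal torsor $\mathcal T\to X$, an open subset of the affine space with one coordinate for each ray of the fan.

\begin{thm}[\cite{CTS77}, using \cite{EM} for (3)]\label{thm:CTS}
Let $F$ be a field containing $k$.
\begin{enumerate}
\item Taking the fiber of $\mathcal T$ gives bijections $T(F)/R=X(F)/R=H^1(F,S)$. The $R$-equivalence classes in $T(F)$ are the orbits of $P(F)$.
\item There is a homomorphism $\theta:CH_0(X_F)\to T(F)/R$ which sends a closed point to the norm of its class from its residue field down to $F$.
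\item A flasque torus split by a cyclic extension has trivial $H^1$. In particular $T(F)/R$ is trivial if $LF/F$ is cyclic.
\end{enumerate}
\end{thm}

We have $\theta\psi=\mathrm{id}$, and we set
\[
\KK(F)=\ker\big(\theta:A_0(X_F)\to T(F)/R\big).
\]
The map $\psi$ is surjective if and only if $\KK(k)=0$, and in that case it is an isomorphism. By part (3), applied to all the finite extensions of $F$, we get that $A_0(X_F)=0$ whenever $LF/F$ is cyclic. In particular $A_0(X_F)$ is always killed by $n$, so it injects into $A_0(X_{F'})$ when $[F':F]$ is prime to $n$.

\begin{defn}
Let $Z(F)$ be the abelian group generated by the isomorphism classes of pairs $(E,t)$, where $E/F$ is a finite field extension and $t\in T(E)/R$, with the only relations $(E,1)=0$. For an \'etale algebra $E$, the symbol $(E,t)$ denotes the sum over its factors. Define
\[
\Psi:Z(F)\to A_0(X_F),\qquad\Psi(E,t)=N_{E/F}\,\psi(t).
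\]
If $z=\sum n_xx$ is a zero-cycle on $X_F$, or on a curve mapping to $X_F$, we write $\langle z\rangle=\sum n_x(F(x),x)\in Z(F)$.
\end{defn}

The map $\Psi$ commutes with extension of scalars. It is onto, since $\Psi\langle z\rangle=z-\deg(z)[1]$.

\begin{lem}\label{lem:relations}
The kernel of $\Psi$ is generated by the elements of the following two types:
\begin{enumerate}
\item[(a)] $(E',t_{E'})-[E':E]\,(E,t)$, where $E'/E$ is a finite extension.
\item[(b)] $\langle\operatorname{div}f\rangle$, where $f$ is a nonconstant function on a smooth projective curve mapping to $X_F$.
\end{enumerate}
\end{lem}

\begin{proof}
These elements lie in the kernel. Modulo type (a), the bracket commutes with push forward of cycles, and every element of $Z(F)$ has the form $\langle z\rangle$ for a cycle $z$ on $X_F$. If $\Psi\langle z\rangle=0$, then $z-\deg(z)[1]$ is a sum of images of principal divisors. Since the bracket of the point $1$ is zero, the lemma follows.
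\end{proof}

\section{Flows and the fundamental class}\label{sec:flows}

Let $k\subseteq E\subseteq L$ and $H=\Gal(L/E)$. Following \cite{David}, consider the Cayley graph with vertex set $H$ and with a directed edge for each ordered pair of vertices. A \emph{flow} is an integer valued function on the edges whose incoming and outgoing sums agree at each vertex. The flows form an $H$-lattice $Fl(H)$, and there is an exact sequence
\begin{equation}\label{eq:flows}
0\longrightarrow Fl(H)\longrightarrow\ZZ[H\times H]\longrightarrow\ZZ H\longrightarrow\ZZ\longrightarrow0
\end{equation}
whose two middle terms are free.

\begin{defn}
We denote by $\UU$ the $E$-torus with character lattice $Fl(H)$. Its function field $L(Fl(H))^H$ is the center of the generic $H$-crossed product for the extension $L/E$.
\end{defn}

Let $A$ be a semilocal $E$-algebra and $A_L=A\otimes_EL$. From (\ref{eq:flows}) we obtain an exact sequence, natural in $A$,
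\begin{equation}\label{eq:cocycles}
\Hom_H(\ZZ[H\times H],A_L^\times)\longrightarrow\UU(A)\longrightarrow H^2(H,A_L^\times)=\Br(A_L/A)\longrightarrow0.
\end{equation}
So every Brauer class on $A$ which is split by $A_L$ comes from a point of $\UU$. The first term is the group of points of a quasi-trivial torus. Hence, over a field, two points of $\UU$ with the same Brauer class are $R$-equivalent.

\begin{lem}\label{lem:universal}
Suppose that $E$ is a $p$-adic field, and let $u\in\UU(E)$ be a point whose Brauer class has invariant $1/|H|$. Then every $t\in T(E)$ is $R$-equivalent to $\phi(u)$ for some homomorphism of tori $\phi:\UU\to T_E$.
\end{lem}

\begin{proof}
The point $u$ is an $H$-homomorphism $Fl(H)\to L^\times$ representing the fundamental class. It induces a map
\[
\hat H^{-2}(H,M^*)\cong\hat H^0(H,M^*\otimes Fl(H))\longrightarrow\hat H^0(H,M^*\otimes L^\times)=T(E)/N_{L/E}T(L).
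\]
Up to sign this is the cup product with the fundamental class, so it is bijective by the Tate--Nakayama theorem \cite[Chapter IX]{Serre}. Now $(M^*\otimes Fl(H))^H=\Hom(\UU,T_E)$, and the map sends $\phi$ to $\phi(u)$. Finally, the elements of $N_{L/E}T(L)$ are $R$-equivalent to $1$, as they come from the quasi-trivial torus $R_{L/E}(T_L)$.
\end{proof}

\section{Zero-cycles over local fields}\label{sec:local}

In this section $k$ is a finite extension of $\QQ_p$. We need the following part of Lichtenbaum's duality.

\begin{thm}[Lichtenbaum \cite{Lich}]\label{thm:Lich}
Let $C$ be a smooth projective geometrically connected curve over a $p$-adic field. A class in $\Br(C)$ which vanishes at every closed point of $C$ is zero.
\end{thm}

\subsection{Crossed products over a curve}

Let $E/k$ be a Galois subextension of $L/k$. Write $H=\Gal(L/E)$ and $m=|H|$. Let $\varpi$ be a uniformizer of $E$, and let $v$ be the valuation of $\bar k$ with $v(\varpi)=1$. Let $\chi$ be the unramified character of order $m$ of the absolute Galois group of $E$ for which the cyclic algebra $(\chi,\varpi)$ has invariant $1/m$.

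Suppose we are given a monic separable polynomial $f\in k[x]$ of degree $d$, an element $c\in k^\times$ and an integer $\rho$ such that
\begin{equation}\label{eq:equilateral}
\begin{gathered}
\text{all the roots of $f$ lie in $E$,}\qquad v(c)+\rho=1,\\
v(a)=v(a-b)=\rho\quad\text{for all roots $a\neq b$ of $f$.}
\end{gathered}
\end{equation}
Let $C$ be the smooth projective curve over $k$ defined by
\[
y^m=g(x),\qquad g(x)=c\,f(x)\,x^{1-d}.
\]
The function $g$ has a simple zero at each root of $f$ and a simple pole at infinity. Therefore $C$ is geometrically connected, there is a single point $Q_a\in C(E)$ above each root $a$, and there is a single point $Q_\infty\in C(k)$ above infinity. Moreover
\begin{equation}\label{eq:divy}
\operatorname{div}(y)=\sum_{f(a)=0}Q_a-Q_\infty-D_0,
\end{equation}
where $D_0$ is supported above $x=0$.

\begin{prop}\label{prop:algebra}
For each root $a$ of $f$ there is a class $\alpha_a\in\Br(C_E)$ such that:
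\begin{enumerate}
\item $\alpha_a$ has invariant $1/m$ at $Q_a$ and at $Q_\infty$.
\item $\alpha_a$ vanishes at $Q_b$ for the roots $b\neq a$, and at the points above $x=0$.
\item $\alpha_a$ vanishes in $\Br(C_L)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h=\varpi^\rho/(x-a)$. Since $g$ is an $m$-th power on $C$, we can define
\[
\alpha_a=(\chi,h)=(\chi,hg),\qquad\text{where}\quad hg=\varpi^\rho c\prod_{b\neq a}\frac{x-b}{x}.
\]
Let $Q$ be a closed point of $C_E$, with residue field $F$ and coordinate $\xi\in F\cup\{\infty\}$.

If $v(\xi-a)=\rho$, then $h$ is invertible at $Q$ and $v(h(Q))=0$. As $\chi$ is unramified, we get that $\alpha_a(Q)=0$. This case includes $\xi=0$ and the roots $b\neq a$.

If $v(\xi-a)>\rho$, then $\xi$ and all the $\xi-b$ with $b\neq a$ have valuation $\rho$. If $v(\xi-a)<\rho$, then all of them have valuation $v(\xi-a)$. In both cases, and also for $\xi=\infty$, the function $hg$ is invertible at $Q$ and its value has valuation $\rho+v(c)=1$. Hence $\alpha_a(Q)=(\chi,\varpi)_F$.

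This shows that $\alpha_a$ is unramified on $C_E$ and proves (1) and (2). The algebra $(\chi,\varpi)$ is split by $L$ because $[L:E]=m$. Thus $\alpha_a$ vanishes at every closed point of $C_L$, and (3) follows from Theorem \ref{thm:Lich}.
\end{proof}

Part (3) says that $\alpha_a$ is the class of an $H$-crossed product, so it defines a curve in $\UU$.

\begin{cor}\label{cor:curve}
Let $t\in T(E)$ and let $a$ be a root of $f$. There is a rational map $\gamma_{a,t}:C_E\dashrightarrow T_E$, defined on the support of $\operatorname{div}(y)$, whose value is $R$-equivalent to $t$ at $Q_a$ and $Q_\infty$, and to $1$ at the other points of this support.
\end{cor}

\begin{proof}
Let $A$ be the semilocal ring of $C_E$ along the support. By (\ref{eq:cocycles}), the class $\alpha_a$ comes from a point of $\UU(A)$. Its values are $R$-equivalent to $u$ at $Q_a$ and $Q_\infty$, and to $1$ at the other points. Compose it with the homomorphism $\phi$ of Lemma \ref{lem:universal}.
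\end{proof}

\subsection{Products and norms}

\begin{prop}\label{prop:additive}
For all $s,t\in T(k)$ we have $\psi(st)=\psi(s)+\psi(t)$.
\end{prop}

\begin{proof}
After an unramified extension of degree prime to $n$, we may assume that $k$ contains two units $a,b$ with distinct reductions. Condition (\ref{eq:equilateral}) then holds for $E=k$, $f=(x-a)(x-b)$, $\rho=0$ and $c=\varpi$. The product $\gamma_{a,s}\gamma_{b,t}$ extends to a morphism $C\to X$. For this morphism, (\ref{eq:divy}) gives
\[
\langle\operatorname{div}y\rangle=(k,s)+(k,t)-(k,st),
\]
and this element is in the kernel of $\Psi$.
\end{proof}

For a finite extension $E/k$ and $t\in T(E)$, set
\[
\delta_{E/k}(t)=N_{E/k}\psi(t)-\psi(N_{E/k}t).
\]

\begin{prop}\label{prop:norm}
If $E/k$ is cyclic of prime degree $\ell\neq p$, then $\delta_{E/k}=0$.
\end{prop}

\begin{proof}
Enlarge $L$ so that it contains $E$. If $E/k$ is unramified, let $f$ be the minimal polynomial of a unit $a$ whose reduction generates the residue extension. Take $\rho=0$, and take for $c$ a uniformizer of $k$. Otherwise $E=k(a)$, where $a^\ell=\pi$ is a uniformizer of $k$, and we take $f=x^\ell-\pi$, $\rho=1$ and $c=1$. Condition (\ref{eq:equilateral}) holds in both cases, in the second one because $\ell\neq p$.

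The norm $\gamma=\prod_{\sigma\in\Gal(E/k)}{}^\sigma\gamma_{a,t}$ is defined over $k$, and extends to a morphism $C\to X$. The points $Q_b$ form a single closed point of $C$ with residue field $E$, and
\[
\gamma(Q_a)=\prod_\sigma\sigma\big(\gamma_{a,t}(Q_{\sigma^{-1}a})\big)
\]
is $R$-equivalent to $t$. In the same way, $\gamma(Q_\infty)$ is $R$-equivalent to $N_{E/k}t$, and the values on $D_0$ are $R$-equivalent to $1$. Therefore $\langle\operatorname{div}y\rangle=(E,t)-(k,N_{E/k}t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Proposition \ref{prop:additive}, $\psi$ is a homomorphism, and it is split by $\theta$. Its cokernel is therefore isomorphic to $\KK(k)$, which is generated by the elements $\delta_{E/k}(t)$.

Fix such an element and a prime $\ell\neq p$. Let $k'$ be the fixed field of an $\ell$-Sylow subgroup in a Galois closure of $E/k$. Every factor $E_i$ of $E\otimes_kk'$ is obtained from $k'$ by a tower of cyclic extensions of degree $\ell$. In a tower $F\subseteq F'\subseteq F''$ we have
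\[
\delta_{F''/F}=N_{F'/F}\,\delta_{F''/F'}+\delta_{F'/F}\,N_{F''/F'},
\]
so $\delta_{E_i/k'}=0$ by Proposition \ref{prop:norm}. By additivity over $k'$, the restriction of $\delta_{E/k}(t)$ to $k'$ is $\sum_i\delta_{E_i/k'}(t)=0$. Thus $\delta_{E/k}(t)$ is killed by $[k':k]$, which is prime to $\ell$. Since $\KK(k)$ is killed by $n$, this proves (1).

For (2), let $k'$ be the fixed field of a $p$-Sylow subgroup of $G$. Then $L/k'$ is cyclic, so $A_0(X_{k'})=0$ and $A_0(X)$ has no $p$-torsion.
\end{proof}

\begin{rem}
The conjugates of a generator of a ramified cyclic extension of degree $p$ are closer to one another than to any element of $k$. Condition (\ref{eq:equilateral}) cannot hold for its minimal polynomial, and this is the reason for the restriction at $p$.
\end{rem}

\section{Zero-cycles over number fields}\label{sec:global}

Let $k$ be a number field, and let $\Sigma$ be a finite set of finite places containing those which ramify in $L$. Denote by
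\[
\lambda:Z(k)\longrightarrow\bigoplus_{v\in\Sigma}Z(k_v)
\]
the map given by extension of scalars. We first show that local relations can be imitated by global ones.

\begin{lem}\label{lem:imitate}
Let $v\in\Sigma$ and $b\in Z(k_v)$ with $\Psi(b)=0$. Then there is $a\in Z(k)$ with $\Psi(a)=0$ such that $\lambda(a)$ equals $b$ at $v$ and $0$ at the other places of $\Sigma$.
\end{lem}

\begin{proof}
Let $k^h$ be the algebraic closure of $k$ in $k_v$. The finite extensions of $k^h$ correspond to those of $k_v$, and the groups $H^1(-,S)$ agree, so $Z(k^h)=Z(k_v)$. The map $A_0(X_{k^h})\to A_0(X_{k_v})$ is injective by specialization, since $k_v$ is a filtered union of smooth $k^h$-algebras having $k^h$-points. We may therefore assume that $b$ is one of the generators in Lemma \ref{lem:relations} over $k^h$.

This generator is defined over a number field $k'\subset k^h$, which has a place with completion $k_v$. The map $Z(k')\to Z(k)$ which forgets the $k'$-structure preserves the kernels of $\Psi$. So we may replace $k$ by $k'$, and $\Sigma$ by the set of places above it, and assume that $b$ is defined over $k$.

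Suppose that $b$ is of type (a), given by $E$, $t$ and an extension $E'/E$ of degree $d$. By weak approximation and Krasner's lemma, there is an \'etale $E$-algebra $A$ of degree $d$ which is isomorphic to $E'$ above $v$ and is split above the other places of $\Sigma$. Then $a=(A,t)-d\,(E,t)$ is as required.

Suppose that $b=\langle\operatorname{div}f\rangle$ for $f:C\to\PP^1$, and write $D_c=f^*(c)$. We claim that for $w\in\Sigma$ and $c_0\in\PP^1(k_w)$, and for $c$ close enough to $c_0$, the elements $\langle D_c\rangle$ and $\langle D_{c_0}\rangle$ of $Z(k_w)$ agree modulo type (a), and are equal if $D_{c_0}$ is reduced. Indeed, over the henselization of $\PP^1_{k_w}$ at $c_0$, the curve decomposes into its henselizations at the points $Q$ of $D_{c_0}$. Each of these is a $k_w(Q)$-scheme on which $\mathcal T$ is constant. The same holds over some \'etale neighborhood of $c_0$, and every $c$ close to $c_0$ lifts to a $k_w$-point of this neighborhood. This proves the claim.

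Now choose $c,c'\in k$ which are close at $v$ to $0$ and $\infty$ respectively, and which are both close to a fixed regular value of $f$ at the other places of $\Sigma$. Then $\langle D_c\rangle-\langle D_{c'}\rangle$ lies in the kernel of $\Psi$. Its image under $\lambda$ is zero outside $v$, and at $v$ it differs from $b$ by elements of type (a), which were treated above.
\end{proof}

The next lemma is proved by moving a cycle in a linear system on a curve, a method which goes back to Salberger \cite{Salb}.

\begin{lem}\label{lem:move}
If $a\in Z(k)$ and $\lambda(a)=0$, then $\Psi(a)=\psi(t_0)$ for some $t_0\in T(k)$.
\end{lem}

\begin{proof}
We may assume that $\dim T\geq2$, since otherwise $A_0(X)=0$. Write $a=(E_2,s_2)-(E_1,s_1)$ with \'etale algebras $E_1,E_2$. Put $E=E_1\times E_2$, $t_1=(s_1,1)$ and $t_2=(1,s_2)$, so that $a=(E,t_2)-(E,t_1)$. The hypothesis says that for each $v\in\Sigma$, the factors of $E_1\otimes k_v$ on which $s_1\neq1$ can be matched with the factors of $E_2\otimes k_v$ on which $s_2\neq1$. Exchanging them gives an automorphism $\sigma_v$ of $E\otimes k_v$ which carries the class $t_1$ to the class $t_2$.

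Let $d=\dim_kE$. By Theorem \ref{thm:CTS}(1), each class in $T(E)/R$ is Zariski dense in $R_{E/k}T$. So $t_1$ is represented by an embedding $x_1:\Spec E\to T\setminus\{1\}$. Denote its image by $z_1$. Fix a projective embedding of $X$. By \cite{AK}, there is a smooth geometrically connected curve $C_0\subset X$ through $z_1$ and $1$, cut out by $\dim X-1$ forms of some degree $e\geq2d$. Let $g$ be its genus and $J$ its Jacobian.

Call a zero-cycle over $k_v$ \emph{good} if it is a sum of distinct $k_v$-points of $T$ which are $R$-equivalent to $1$. This is an open condition. For $N>2g$, let $B_{N,v}\subseteq J(k_v)$ be the set of the classes $D-N[1]$, where $D$ is a good divisor of degree $N$ on $C_0$. It is nonempty, and it is open since the Abel--Jacobi map is smooth in degree $N$.

\emph{Step 1. There is $N>2g$ with $N\equiv1\pmod n$ such that $0\in B_{N,v}$ for all $v\in\Sigma$.} Choose $\beta_v\in B_{2g+1,v}$ and an open subgroup $O_v$ of the profinite group $J(k_v)$ with $\beta_v+O_v\subseteq B_{2g+1,v}$. Let $j$ be a positive multiple of $n$ with $j\beta_v\in O_v$ for all $v\in\Sigma$. Then
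\[
0=(j-1)\beta_v+(\beta_v-j\beta_v)
\]
is a sum of $j$ elements of $B_{2g+1,v}$. The corresponding linear systems have no base points, so we can represent these elements by good divisors with disjoint supports which avoid $1$. Adding them up together with the point $1$, we see that $N=j(2g+1)+1$ has the required property.

\emph{Step 2. Choice of a curve.} Since $B_{N,v}$ is a neighborhood of $0$, there is an embedding $x_{2,v}\in C_0(E\otimes k_v)$, close to $\sigma_v(x_1)$, whose image $z_{2,v}$ is disjoint from $z_1\cup\{1\}$ and satisfies $z_{2,v}-z_1\in B_{N,v}$. It lies in $T$ and has class $t_2$. By weak approximation for the quasi-trivial torus $R_{E/k}P$, the class $t_2$ has a representative $x_2\in T(E)$ as close as we wish to all the $x_{2,v}$. Let $z_2$ be its image, so that $\Psi(a)=z_2-z_1$.

Any $2d+1$ distinct points impose independent conditions on forms of degree $e$. Hence the space of forms vanishing on $z_1\cup z_2\cup\{1\}$ varies continuously with $z_2$. By weak approximation in this space, there is a smooth complete intersection curve $C\subset X$ over $k$, passing through $z_1\cup z_2\cup\{1\}$, whose equations are close to those of $C_0$ at every $v\in\Sigma$. The Abel--Jacobi map in degree $N$ of the family of all the smooth complete intersections is smooth, and therefore open on $k_v$-points. If the approximations are close enough, it follows that for each $v\in\Sigma$ the divisor $z_2-z_1+N[1]$ is linearly equivalent on $C_{k_v}$ to a good divisor.

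\emph{Step 3. Choice of a closed point.} The linear system $|z_2-z_1+N[1]|$ on $C$ is a projective space over $k$. Its universal divisor is a projective bundle over $C$, and so is geometrically irreducible. By Hilbert's irreducibility theorem with weak approximation \cite{Eke}, the system contains a closed point $Q$ which is good at every $v\in\Sigma$, and whose residue field $F$ is linearly disjoint from $L$.

The class $t\in H^1(F,S)$ of $Q$ is trivial at the places above $\Sigma$. It is trivial at all the other places by Theorem \ref{thm:CTS}(3), so $t\in\Sha^1(F,S)$. By Tate's duality \cite{Tate}, this finite group is dual to the kernel of
\[
H^2(G,\Pic X_L)\longrightarrow\prod_wH^2(G_w,\Pic X_L),
\]
where $G_w$ runs over the decomposition groups of $LF/F$. Every $v\in\Sigma$ splits completely in $F$. Hence the decomposition groups of $LF/F$ and of $L/k$ are the same, namely those above $\Sigma$ together with all the cyclic subgroups. Thus $\Sha^1(F,S)$ and $\Sha^1(k,S)$ have the same order. The restriction map between them is injective, as $[F:k]=N\equiv1\pmod n$, and so it is bijective. We conclude that $t$ comes from some $t_0\in T(k)/R$, and
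\[
\Psi(a)=Q-N[1]=\Psi(F,t)=N\psi(t_0)=\psi(t_0).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:injective}
The map $\KK(k)\to\bigoplus_{v\in\Sigma}\KK(k_v)$ is injective.
\end{prop}

\begin{proof}
Let $z=\Psi(a)$ be in the kernel. By Lemma \ref{lem:imitate} we can modify $a$, without changing $z$, so that $\lambda(a)=0$. Then $z=\psi(t_0)$ by Lemma \ref{lem:move}, and the class of $t_0$ is $\theta(z)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global} and Corollary \ref{cor:global}]
The element $\psi(st)-\psi(s)-\psi(t)$ belongs to $\KK(k)$, and it vanishes at the places of $\Sigma$ by Proposition \ref{prop:additive}. Hence it is zero, so $\psi$ is a homomorphism split by $\theta$.

Clearly $\psi$ sends $\Sha^1(k,S)$ to everywhere locally trivial classes. Conversely, if $z$ is such a class, then $\theta(z)\in\Sha^1(k,S)$. The difference $z-\psi\theta(z)$ is then a locally trivial element of $\KK(k)$, so $z=\psi\theta(z)$. This proves the theorem.

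Under the hypothesis of the corollary, $\KK(k_v)=0$ for all $v\in\Sigma$ by Theorem \ref{thm:local}(2), and therefore $\KK(k)=0$. The group $H^1(k,S)$ is finite, since it maps to the finite group $\bigoplus_{v\in\Sigma}H^1(k_v,S)$ with kernel $\Sha^1(k,S)$.
\end{proof}

\section{Zero-cycles over Laurent series fields}\label{sec:laurent}

Let $k$ and $L$ be as in Theorem \ref{thm:laurent}, so that $G\cong(\ZZ/p)^r$. The fan of $X$ defines a complex toric variety $Y$ with a $G$-action, and $X$ is its twist by $L/k$. Similarly, $\mathcal T$ is the twist of a $G$-equivariant torsor over $Y$ under a complex torus $S_0$. Each fixed point $y\in Y^G(\CC)$ is a point of $X(k)=Y(L)^G$.

\begin{defn}
A \emph{cluster} is a connected component of $\bigcup_{[G:H]=p}Y^H$ which meets $Y^G$.
\end{defn}

We will see that clusters play the role which the connected components of the real locus play for zero-cycles on real varieties \cite{CTI}. A related phenomenon for the $K$-groups of tori was found by Spiess and Yamazaki \cite{SY}.

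\begin{lem}\label{lem:clusters}
Every point of $X(k)$ is $R$-equivalent to a point of $Y^G(\CC)$. Two fixed points in the same cluster are $R$-equivalent in $X(k)$.
\end{lem}

\begin{proof}
For $y\in Y^G(\CC)$, let $c(y)\in H^1(G,S_0(\CC))$ be the class of the fiber of the torsor. Let $\OO$ be the ring of the rank $r$ valuation of $L$, with residue field $\CC$. A point $x\in X(k)$ lies in $Y(\OO)^G$, so it has a reduction $y\in Y^G(\CC)$ and a class in $H^1(G,S_0(\OO))$. The principal units of $\OO$ are uniquely divisible, so this group equals $H^1(G,S_0(\CC))$ and the class of $x$ is $c(y)$. The first assertion now follows from Theorem \ref{thm:CTS}(1).

For distinct subgroups $H,H'$ of index $p$ we have $Y^H\cap Y^{H'}=Y^G$. For the second assertion it is thus enough to consider fixed points $y,y'$ in the same component of some $Y^H$. The class of the fiber in the finite group $H^1(H,S_0(\CC))$ is locally constant on $Y^H(\CC)$. Hence $c(y)-c(y')$ comes from $H^1(G/H,S_0(\CC)^H)$. The cocharacter lattice $\Lambda$ of $S_0$ is coflasque. Therefore $S_0^H$ is connected, and its cocharacter lattice $\Lambda^H$ is a coflasque lattice for the cyclic group $G/H$. By Theorem \ref{thm:CTS}(3), the twist of $S_0^H$ has trivial $H^1$ over $k$, so $c(y)-c(y')$ vanishes in $H^1(k,S)$.
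\end{proof}

For a complex $G$-variety $W$, let $Ch(W)$ be its equivariant Chow group modulo $p$ \cite{EG}. It is a module over the polynomial ring $\mathcal R=Ch(\mathrm{pt})=\mathrm{Sym}_{\FF_p}\Hom(G,\CC^\times)$, in which the characters are the linear forms. The proof of the following lemma adapts the localization argument of Chang and Skjelbred \cite{CS}.

\begin{lem}\label{lem:degree}
For each cluster $\Gamma$ there is an $\mathcal R$-linear map $\deg_\Gamma:Ch(Y)\to\mathcal R$, which lowers the codimension by $\dim Y$, such that for $y\in Y^G(\CC)$ we have $\deg_\Gamma[y]=1$ if $y\in\Gamma$ and $\deg_\Gamma[y]=0$ otherwise.
\end{lem}

\begin{proof}
We first note that for any $G$-variety $W$ and any $H\leq G$, the push forward $Ch(W^H)\to Ch(W)$ becomes surjective after inverting the characters which are nontrivial on $H$. By the localization sequence, it suffices to show that $Ch(W)$ becomes zero when $W^H$ is empty. By noetherian induction, we may assume that $G$ is transitive on the irreducible components of $W$, and we may shrink $W$. The kernel of the action does not contain $H$, so some character $\chi$ is trivial on this kernel and nontrivial on $H$. A dense invariant open subset carries an invertible function of weight $\chi$, and so its Chow group is killed by $\chi$.

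Let $F$ run over the components of $Y^G$ contained in $\Gamma$, and define
\[
\deg_\Gamma(z)=\sum_F\int_F\frac{z|_F}{e(N_{F/Y})},
\]
where $e$ is the equivariant top Chern class. This expression lies in the ring obtained from $\mathcal R$ by inverting all the nontrivial characters. It has the stated degree and, by the self-intersection formula, the stated values on fixed points. We must show that it lies in $\mathcal R$.

Let $\chi\neq0$ be a character with kernel $H$. After multiplying $z$ by a product of characters which are not proportional to $\chi$, it becomes the push forward of some $z'\in Ch(Y^H)$. The variety $W=Y^H\cap\Gamma$ is a $G$-stable union of components of $Y^H$, so it is smooth and projective. For the push forward of $z'$, the sum above equals
\[
\sum_F\int_F\frac{z'|_F}{e(N_{F/W})}=\int_Wz'\in\mathcal R.
\]
This last equality holds for classes pushed forward from $W^G$, and hence for all classes by the first paragraph. So $\chi$ does not divide the denominator of $\deg_\Gamma(z)$. As this is true for every $\chi$, we get that $\deg_\Gamma(z)\in\mathcal R$.
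\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:laurent}]
By Lemma \ref{lem:clusters}, the classes in $T(k)/R$ are represented by fixed points $y_j$ which lie in distinct clusters $\Gamma_j$. Suppose that $\sum n_j[y_j]=0$ in $CH_0(X)/p$, and let $\zeta=\sum n_j[y_j]\in Ch(Y)$.

The relation already holds over a finitely generated extension $k'\subset k$ of $\CC(t_1,\dots,t_r)$. Let $W$ be a smooth projective $G$-variety with function field $k'(t_1^{1/p},\dots,t_r^{1/p})$. The group $CH_0(X_{k'})/p$ is the direct limit of the codimension $\dim Y$ parts of $Ch(Y\times U)$, over the dense invariant open subsets $U\subseteq W$. So the pull back of $\zeta$ vanishes on some $Y\times U$. By equivariant resolution \cite{RY}, we may assume that $W\setminus U$ is a union of smooth $G$-stable divisors $D_i$. The pull back of $\zeta$ to $Y\times W$ is then a sum of classes pushed forward from the $Y\times D_i$.

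The valuation of $L$ is $G$-invariant and has residue field $\CC$, so its center is a fixed point $w\in W(\CC)$. Restrict the last equality to $Y\times\{w\}$. The divisors which miss $w$ contribute nothing, and by the self-intersection formula the others give
\[
\zeta=\sum_i\chi_i\zeta_i.
\]
Here $\chi_i$ is the character of the normal line to $D_i$ at $w$, and $\zeta_i\in Ch(Y)$ has codimension $\dim Y-1$. The element $\deg_{\Gamma_j}(\zeta_i)\in\mathcal R$ has degree $-1$, so it is zero. Hence $n_j=\deg_{\Gamma_j}(\zeta)=0$ in $\FF_p$.

Now let $r=2$, and let $E/k$ be a finite extension. The absolute Galois group of $k$ is $\hat\ZZ^2$. If $p$ divides $[E:k]$, then $E\cap L\neq k$, so $LE/E$ is cyclic and $T(E)/R$ is trivial. Otherwise $\Gal(LE/E)=G$, and the first paragraph in the proof of Lemma \ref{lem:clusters} shows that every $E$-point is $R$-equivalent to a point of $Y^G(\CC)$. Thus $CH_0(X)$ is generated by rational points.
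\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:counter}]
If $s,t$ are distinct nontrivial elements of $T(k)/R$, then $[st]-[s]-[t]+[1]\neq0$ by Theorem \ref{thm:laurent}. In this case $\psi$ is not a homomorphism, and so it is not surjective either. It suffices therefore to show that $T(k)/R$ has at least three elements.

(1) For the norm one torus we have $T(k)/R=\hat H^{-1}(G,L^\times)$ by \cite{CTS77}. The $G$-module $L^\times$ is the product of a uniquely divisible module and the group of monomials $c\,t_1^{i/p}t_2^{j/p}$ with $c\in\CC^\times$. The monomials of norm one form $\mu_{p^2}$, and the quotients $\sigma(x)/x$ of monomials form $\mu_p$. Hence $T(k)/R$ has order $p$.

(2) Let $(a_1,\dots,a_5)=(t_1,\,t_2,\,t_1t_2,\,t_3,\,t_1t_3)$ and $K_i=k(\sqrt{a_i})$. Consider the torus of dimension $10$
\[
T'=\Big\{(x_1,\dots,x_5,y)\in\prod_iR_{K_i/k}\GG_m\times\GG_m\;\Big|\;\prod_iN_{K_i/k}(x_i)=y^2\Big\}.
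\]
Let $T$ be its quotient by the subtorus $\GG_m^5$ where the $x_i$ are scalars and $y=\prod x_i$. Then $\dim T=5$, and $T(k)/R=T'(k)/R$ by Hilbert 90. The norms from $K_i$ form the group $k^{\times2}\cup a_ik^{\times2}$. Writing $N(x_i)\in a_i^{\nu_i}k^{\times2}$ therefore defines a homomorphism $\nu:T'(k)\to\FF_2^5$. Its image is the group of relations between the $a_i$ modulo squares, which has order $4$.

We check that $\nu$ is constant on $R$-equivalence classes. Take a point of $T'(k(z))$ which is defined at $z=0$ and $z=1$, and factor each $N(x_i(z))$ as a constant times powers of monic irreducible polynomials. If such a polynomial $q$ has an odd exponent for the index $i$, then $K_i$ embeds in $k[z]/(q)$. Since the product of the five norms is a square, $q$ also has an odd exponent for some $j\neq i$. Then $q(0)$ and $q(1)$ are norms from both $K_i$ and $K_j$, so they are squares. It follows that $N(x_i(0))$ and $N(x_i(1))$ agree modulo squares, and $T(k)/R$ has at least four elements.
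\end{proof}

\begin{rem}
The tori and the points used in this proof are defined over $\CC(t_1,\dots,t_r)$, and in part (2) even over $\QQ(\sqrt{-1})(t_1,t_2,t_3)$. Hence $\psi$ fails to be a homomorphism over these fields as well, and Theorem \ref{thm:global} does not extend to all finitely generated fields.
\end{rem}

\end{document}
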